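# Cardy's formula and SLE₆ for the high-temperature Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin clusters of the Ising model on the triangular lattice satisfy Cardy's formula at every inverse temperature $0\le\beta<\beta_c$, under arbitrary boundary conditions. We also prove that the Dobrushin interface converges to chordal SLE₆. This is Smirnov's conjecture for the loop $O(1)$ model in the range $1/\sqrt3<x\le1$.

## 1. Introduction

View the sites of the triangular lattice $\mathbb T$ as hexagons. Call spin $+1$ black and spin $-1$ white. Fix $0\le\beta<\beta_c=\frac14\log3$, with no external field.

A *discrete domain* is a Jordan domain that is a finite union of hexagons. Discrete domains $\Omega_n$ with marked boundary vertices *approximate* a marked Jordan domain $\Omega$ if $n^{-1}\partial\Omega_n\to\partial\Omega$ uniformly as parametrized curves and the rescaled marks converge. If a conformal map onto the upper half-plane sends counterclockwise marks $a,b,c,d$ to $0,u,1,\infty$, put
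$$\Pi(\Omega)=F(u)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\int_0^u (s(1-s))^{-2/3}\,ds .$$

**Theorem 1.** *Let $(\Omega_n;a_n,b_n,c_n,d_n)$ approximate $(\Omega;a,b,c,d)$. Consider the Ising model in $\Omega_n$ with arbitrary boundary conditions, each exterior spin being $+1$, $-1$ or $0$ (free). The probability that a black path in $\Omega_n$ joins the arcs $a_nb_n$ and $c_nd_n$ tends to $\Pi(\Omega)$.*

**Theorem 2.** *Let $(\Omega_n;a_n,b_n)$ approximate $(\Omega;a,b)$, with no hexagon bordering both boundary arcs. Fix the hexagons of $\Omega_n$ along one arc to be black and those along the other to be white. The rescaled interface from $a_n$ to $b_n$ converges in law to chordal SLE₆ in $(\Omega;a,b)$, for the uniform metric on curves modulo parametrization.*

**Previous results.** At $\beta=0$ these theorems are due to Smirnov [S1] and Camia–Newman [CN]. At $\beta_c$ the limit is expected to be SLE₃, as proved on the square lattice in [CDHKS]. Theorem 2 is the ferromagnetic $O(1)$ case of [S2, Conjecture 3], with $x=e^{-2\beta}$.

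For $0<\beta<\beta_c$, Bálint, Camia and Meester [BCM] showed that the spin clusters are critical. Tassion and Vanneuville [TV] derived box-crossing estimates from [KT] and proved sharp noise sensitivity. Feng [F] states the free-boundary case of Theorem 1 as a conjecture, gives a heuristic derivation, and announces a detailed proof in a forthcoming paper. I know of no previous proof of either theorem for any $\beta\in(0,\beta_c)$.

For other models, Cardy's formula is known in some specially constructed dependent cases [CNS, CL]. Recent preprints of OpenAI establish it for Voronoi percolation [O1] and for bond percolation on $\mathbb Z^2$ [O2].

**Method and credit.** As proposed in [F], we switch colours conditionally on the Fortuin–Kasteleyn clusters and place each cluster at its barycentre. The overall plan is that of [O1]. It is the source of the rims, the splitting of displacements into two fields, their orthogonality, the smallness of closed sums, and the idea of closing open arcs through fixed local configurations. We prove everything we need from these two papers. The Bernoulli case of Lemma 3 is due to Garban [SS, Appendix B]; the idea of counting clusters in its proof is from [BN].

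The main work is to pass from closed rims to open arcs in the dependent model. We prove a maximal inequality (§4), deduce that a loop-erased sum is asymptotically additive along interfaces (§5), and show that this sum must be linear in the displacement (§6). Sections 7–9 deduce the theorems.

## 2. Preliminaries

Let $P$ be the infinite-volume Gibbs measure. We use the FKG inequality, the Markov property and monotonicity in boundary conditions freely. To *pin* spins is to condition on their values. We write $o_P(n)$ for a variable whose ratio to $n$ tends to $0$ in probability.

In §§2–6, distances, squares and directions refer to linear coordinates in which $\mathbb T=\mathbb Z^2$. Displacements are still regarded as complex numbers through the equilateral embedding. An *$r$-box* $b$ is a square of the grid $r\mathbb Z^2$, and $kb$ is the concentric square $k$ times as large.

We use three known facts.

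**(M)** On any subgraph of $\mathbb T$, under any pinning, changing the values pinned on $V$ changes the law of the spins in $U$ by at most $C|U|e^{-c\,\mathrm{dist}(U,V)}$ in total variation.

Indeed, by [DSS, Theorem 1.1], the influence of $V$ on one spin is largest without external fields or other pinned spins. It then decays exponentially [ABF]. A monotone coupling and a union bound give (M).

**(R)** Let $\Gamma$ be a curve of length at most $Kr$, with $r$ large. With probability at least $c_K$, a black path follows $\Gamma$ within distance $r/2$, whatever the spins at distance more than $r$ from $\Gamma$. This follows from [TV, (BXP)] and FKG. The same holds for white.

**(H)** Three arms of alternating colours go from distance $r$ to distance $R$ in a lattice half-plane with probability at most $C(r/R)^2$ [TV, §A.2.2].

By (R), under any pinning outside an annulus of radii $1\le r<R$,
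$$P(\text{a monochromatic path crosses the annulus})\le C(r/R)^c. \tag{1}$$
In particular all interfaces are finite loops. Orient them with black on the left. A *segment* $I$ is a part of a loop between two mid-edges, possibly the whole loop. Its displacement is $\Delta I$.

For an $r$-box $b$, let $N(b)$ be one plus the maximal number of disjoint segments of diameter at least $r/5$ that meet $10b$. Then
$$N(b)\text{ has an exponential tail, uniformly in } r \text{ and in pinnings outside }11b. \tag{2}$$
To see this, it suffices to count the white clusters crossing each of a bounded number of annuli. Reveal these clusters one at a time. Each has a black boundary, so by monotonicity and (R), another exists with conditional probability at most $1-c$.

**Cells.** Mark the edges of $\mathbb T$ independently with probability $1-e^{-2\beta}$. The *cells* are the clusters of marked edges joining equal spins, viewed as unions of hexagons. By the Edwards–Sokal coupling, given the cells, their colours are independent and fair. Their diameters have exponential tails [ABF].

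At scale $n$ we discard the event that a cell in the region studied has diameter more than $\log^2n$. Its probability is smaller than every power of $n$. The cells along a segment are then determined by the spins and marks within $2\log^2n$ of it. We always apply (M) to these local versions.

**Lemma 3.** *Let $\alpha(r,R)$ be the probability that four disjoint segments cross the annulus between concentric squares of sides $r$ and $R$. Then $\limsup_n\alpha(\varepsilon n,n)\le C\varepsilon^{1+c}$.*

*Proof.* Let $B$ be a square of side $n/2$. Let $X$ count the white clusters of $B$ that contain a crossing of $B\setminus\frac34B$. Then $EX^2\le C$. Given the spins outside $\frac34B$, the variable $X$ is increasing in the others.

Choose $\asymp\varepsilon^{-2}$ squares $b\subset\frac12B$ of side $2\varepsilon n$, with the squares $3b$ disjoint. Let $X_b^+$ and $X_b^-$ be the values of $X$ after making $b$ black or white. Four crossings give two distinct white clusters of $B\setminus b$ joining $b$ to $\partial B$. Hence $E[X_b^+-X_b^-]\ge\alpha(\varepsilon n,n)$.

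Let $Y_b$ be the indicator of a black circuit around $b$ in $2b\setminus b$, minus that of a white circuit. On the first event $X=X_b^+$, and on the second $X=X_b^-$. Given the spins outside $\frac34B$, both events have probability $q+o(1)$, with $q\ge c$. By FKG,
$$E[XY_b]\ge c\,\alpha(\varepsilon n,n)-o(1).$$

Determine $X$ by exploring, site by site, the white clusters touching $\partial B$. Let $V_b$ be the event that the exploration reaches $3b$. By (1), $P(V_b)\le C\varepsilon^c$. By (M), $Y_b$ has negligible conditional mean given the spins outside $3b$. These spins determine $X1_{V_b^c}$, so $E[XY_b]=E[XY_b1_{V_b}]+o(1)$.

The variables $Y_b1_{V_b}$ are orthogonal up to $o(1)$: split according to which of the two squares is reached last, and condition on the spins outside it. By Cauchy–Schwarz, $\sum_bE[XY_b]\le C\varepsilon^{-1+c/2}+o(1)$. ∎

## 3. Rims and colour switching

A *map* is a finite graph $G$ on the sphere, with degrees 2 or 3, in which every edge separates two different faces. Call its faces cells and its vertices of degree 3 *junctions*. Colour the cells independently and fairly.

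A *step* of an interface loop $\ell$ is a pair $(x,e)$, where $x$ is a junction on $\ell$ whose third edge $e$ points to the left. The black cell on the left of $\ell$ changes exactly at the steps. The cell on the right is the *white cell* of the step. Two steps of $\ell$ belong to the same *rim* if their third edges lie in the same component of $G\setminus\ell$.

Planarity gives the following facts.

1. Distinct rims do not interlace along $\ell$. The cell entered at one step is the cell left at the next step of the same rim, as one sees by following the boundary of the component. Thus a rim is a simple cycle of black cells.
2. Two visits of $\ell$ to the same black cell cut $\ell$ into arcs that share no other black cell and no rim. Hence the rims are the only simple cycles formed by steps of $\ell$. At most one loop runs between a given black cluster and a given white cluster. So **a simple cycle of steps whose white cells lie in one white cluster is a rim**.
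3. Given a segment $I$, erase every rim all of whose steps lie in $I$. The remaining steps form the loop erasure $\pi(I)$ of the walk of black cells along $I$. We call $\pi(I)$ a *rim path*. It depends only on $I$ and the adjacent cells. Its subpaths are of the form $\pi(I')$ with $I'\subset I$. Proper arcs of rims are also rim paths.

Put $\omega=e^{2\pi i/3}$. Index the edges at each junction counterclockwise by $\mathbb Z/3$.

**Lemma 4** (cf. [O1, KhS]). *For distinct junctions $x,z$, the probability that $(x,e_i)$ and $(z,f_j)$ are steps of the same rim depends only on $i+j$. Consequently, for every function $g$ and either sign,*
$$E\sum_{\gamma\ \mathrm{rim}}\Big|\sum_{(x,e_j)\in\gamma}g(x)\omega^{\pm j}\Big|^2=\frac38\sum_x|g(x)|^2. \tag{3}$$

*Proof.* The interfaces form a uniform even subgraph of $G$, and its two colourings are equally likely. Fix a cycle $\ell$ through $x,z$ that avoids $e_i,f_j$ and has these edges in one component of $G\setminus\ell$. Fix a path from $x$ to $z$ in that component.

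Symmetric difference with this path is a bijection between two families:

- even subgraphs containing $\ell$;
- subgraphs consisting of $\ell$, a third path from $x$ to $z$, and disjoint cycles.

Sum over $\ell$. The probability in question is then proportional to the number of subgraphs consisting of three disjoint paths from $x$ to $z$ and disjoint cycles, with $e_i$ and $f_j$ on the same path. Three such paths reverse cyclic order: they pair $e_i$ with $f_{k-i}$ for some $k$. This proves the first claim.

The off-diagonal terms of (3) vanish because $\sum_{i+j=k}\omega^{i-j}=0$. Each pair $(x,e_j)$ is a step with probability $1/8$. ∎

Return to the Ising model and the graph of cell boundaries. At a junction $x$, let $d(x,e_j)$ be the barycentre of the cell to the right of the outgoing edge $e_j$, minus that of the cell to its left. These three numbers sum to zero, so
$$d(x,e_j)=p_x\omega^j+q_x\omega^{-j}.$$
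Both terms are independent of the choice of $e_0$ and are covariant under lattice rotations. The variables $p_x,q_x$ have all moments. For a set of steps $\pi$ and a function $\phi$, define
$$A_\phi(\pi)=\sum_{(x,e_j)\in\pi}\phi(x)p_x\omega^j,\qquad A'_\phi(\pi)=\sum_{(x,e_j)\in\pi}\phi(x)q_x\omega^{-j},\qquad D_\phi=A_\phi+A'_\phi .$$
Write $A_\phi(I)=A_\phi(\pi(I))$, and omit $\phi$ when $\phi=1$. Then $D(I)=\Delta I+O(\log^2n)$. If $I$ is a whole loop, then $\pi(I)$ is empty and $A(I)=0$.

Fix an arbitrary $R$ and let $\Lambda_n=[-Rn,Rn]^2$. Constants in statements about $\Lambda_n$ may depend on $R$.

**Lemma 5.** *For fixed $\varepsilon>0$, the maximum of $|A(\gamma)|$ over rims $\gamma\subset\Lambda_n$ of diameter at least $\varepsilon n$ is $o_P(n)$.*

*Proof.* Root each rim at its lexicographically first step. Let $e(t)$ be the expected sum of $|A(\gamma)|^2$ over rims of diameter at least $t$ rooted in a fixed fundamental domain.

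Merge all cells not contained in a large square into one cell, and apply (3) given the cells. Loops not touching the merged cell are unchanged. Dividing by the area and letting the square grow gives $e(0)<\infty$. Rims are finite, so $e(t)\to0$. The expected square of our maximum is at most $Cn^2e(\varepsilon n)$. ∎

## 4. A maximal inequality

For an $r$-box $b$, let $M_\phi(b,\varepsilon)$ be the maximum of $|A_\phi(\pi)|$ over rim paths $\pi\subset5b$ of diameter at most $\varepsilon r$ that belong to loops of diameter at least $r$. Put $M_\phi(b)=M_\phi(b,10)$.

**Proposition 6.** *For deterministic $|\phi|\le1$ and $\varepsilon\le10$,*
$$\|M_\phi(b,\varepsilon)\|_{3/2}\le C(\varepsilon^cr+r^{3/4}).$$
*The same holds for $A'$. Both bounds hold under $P(\cdot\mid\mathcal O)$ for any event $\mathcal O$ of probability at least $1/r$ determined by the spins outside $50b$.*

*Proof.* We may assume that $r$ is large and that all cells meeting $30b$ have diameter at most $\log^2r$. The complementary event contributes negligibly, since $M_\phi\le\sum_{x\in5b}|p_x|$.

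Let $a\subset5b$ be an $s$-box, where $s=2^{-k}r\ge r^{1/4}$. Let $K(a)$ be the maximum of $|A_{\phi1_a}(\pi)|$ over rim paths whose first and last steps are outside $11a$. We first bound $K(a)$.

*An exploration.* Condition on the cells. Call a cell *outer* if it is not contained in $10a$, and *central* if it meets $4a$. Reveal the colours of the outer cells. Then, as long as possible, reveal a non-central cell that shares a vertex with two revealed cells of opposite colours. Every revealed cell is joined to an outer cell by a revealed path of its own colour.

Let $U$ be the component of unrevealed cells containing the central cells. Its complement is connected, so $U$ is a Jordan domain. Its cells still have independent fair colours. Call *tips* the points of $\partial U$ where the colour outside $U$ changes. Every tip lies on a central cell.

The interface leaving $U$ at a tip must exit $9a$ before returning to $U$. Otherwise this interface and $U$ would separate one of the two revealed cells at the tip from the outer cells. Hence there are at most $N(a)$ tips.

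*Auxiliary maps.* For each arc $J$ of $\partial U$ between two tips, form a map by adding to $U$ a white cell along $J$ and a black cell along the rest of $\partial U$. Let $S(a)$ be the sum of $|A_{\phi1_a}(\gamma)|^2$ over all rims of all these maps. Prescribing two colours costs a factor 4 in (3). Thus
$$E[S(a)\mid\text{cells, exploration}]\le\tfrac32(\#\text{tips})^2\sum_{x\in a}|p_x|^2. \tag{4}$$

Let $\pi$ be as in the definition of $K(a)$. Consider one of its excursions in $U$, including the entering and leaving steps. It is a black crosscut of $U$. The white cells of its steps lie on its right, in a white cluster that extends outside $U$. Each of them is therefore connected, on the right of the crosscut, to a white part of $\partial U$.

Let $J$ be the smallest boundary arc on the right containing all these white parts. Its ends are tips. In the map associated with $J$, the excursion closes through the added black cell into a simple cycle. All its white cells are connected to the added white cell. By fact 2, this cycle is a rim.

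Different excursions occupy disjoint parts of the interface, so at most $N(a)$ of them meet $a$. By Cauchy–Schwarz,
$$K(a)^2\le N(a)S(a). \tag{5}$$

*Summing over scales.* Let $\mathcal A_a$ be the event that a black path outside $11a$ goes from $\partial(11a)$ to distance $r/4$. Take it to be the sure event if $s>r/100$. It is determined by the outer cells, and it holds if a loop of diameter at least $r$ meets $a$. By (1), (2), (4) and Hölder's inequality,
$$\sum_aE[S(a)1_{\mathcal A_a}]\le C4^ks^22^{-ck}=Cr^22^{-ck}.$$
Also $\|\max_aN(a)\|_3\le C(k+1)$. So (5) and Hölder's inequality give
$$\big\|\max_aK(a)1_{\mathcal A_a}\big\|_{3/2}\le C\sqrt{k+1}\;2^{-ck/2}\,r. \tag{6}$$

Now take $\pi$ as in the definition of $M_\phi(b,\varepsilon)$. Consider the maximal dyadic boxes $a\subset 5b$, of side between $r^{1/4}$ and $r$, such that $11a$ contains neither end of $\pi$. There are boundedly many of each size, and those of side more than $\varepsilon r$ miss $\pi$. The steps not covered by these boxes contribute $O(r^{1/2}\log^2r)$. Summing (6) over $2^{-k}\le\varepsilon$ proves the bound.

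The proof for $A'$ is identical. Conditioning on $\mathcal O$ does not affect (1), (2) or (4), and the cell estimates persist by (M). ∎

Call a segment *admissible* if it lies in $\Lambda_n$ and its loop has diameter at least $n/R$. Proposition 6 implies that $\max|A(I)|/n$ over admissible segments is tight. It also gives, for every $\eta>0$,
$$\lim_{\varepsilon\to0}\limsup_nP\big(|A(I)|>\eta n\text{ for some admissible }I\text{ with }\operatorname{diam}\pi(I)\le\varepsilon n\big)=0. \tag{7}$$
For $r=\varepsilon n$, Hölder's inequality, (1) and (2) give
$$E\big[N(b)(M_\phi(b)+r)\,;\ b\text{ meets an admissible segment}\big]\le Cr\varepsilon^c. \tag{8}$$

## 5. Additivity along interfaces

**Proposition 7.** *Uniformly over admissible segments $I$ and their decompositions into consecutive segments $I_1,I_2$,*
$$A(I)=A(I_1)+A(I_2)+o_P(n).$$

*Proof.* By fact 3, $A(I_1)+A(I_2)-A(I)$ is the sum of $A(\gamma)$ over the rims contained in $I$ that have steps in both $I_1$ and $I_2$. In the order along $I$, these rims are nested around the cutting point. They form a chain $\gamma_1,\dots,\gamma_k$ in which consecutive rims share a cell. The steps of any subchain form two rim paths, one in $\pi(I_1)$ and one in $\pi(I_2)$.

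Let $r\ll\rho$ be small fixed multiples of $n$. Remove the longest initial subchain of diameter at most $\rho$, together with the next rim. Do the same at the other end. By (7) and Lemma 5, the removed rims contribute an arbitrarily small multiple of $n$, with high probability, if $\rho/n$ is small.

Split the remaining chain greedily into groups. Each group is a maximal, possibly empty, subchain of diameter at most $r$, followed by one more rim if one remains. Suppose the first step of a group lies in the $r$-box $b$. We make three observations.

- If the extra rim has diameter less than $r/2$, the group lies in $5b$ and contributes at most $2M(b)$. Otherwise it contributes at most $2M(b)+o_P(n)$, by Lemma 5.
- At most $N(b)$ groups start in $b$. Indeed, every group except the last spans a segment of diameter at least $r/5$ in $I_1$ or $I_2$, and these segments are disjoint.
- Four disjoint segments go from $51b$ to distance $\rho/10$. Indeed, the first and last steps of the group's first rim lie on one cell. They cut the loop into two arcs, each containing one of the removed parts of the chain.

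The number of groups is tight. So, up to $o_P(n)$, their total contribution is at most $2\sum N(b)M(b)$, summed over the boxes with these four crossings. This bound does not depend on $I$.

Apply Lemma 3, and then (2) and Proposition 6 conditionally on the four crossings. For large $n$ the expectation of the bound is at most
$$C(n/r)^2\,r\,(r/\rho)^{1+c}=Cn\,(n/\rho)(r/\rho)^c.$$
Let $r/n\to0$, and then $\rho/n\to0$. ∎

By iteration, the proposition applies to any tight number of pieces.

## 6. Rigidity

Write $\phi_n(z)=\phi(z/n)$. This section proves the following.

**Proposition 8.** *Every sequence $n\to\infty$ has a subsequence and a constant $\lambda\in\mathbb C$ such that, for every $R$ and every Lipschitz $\phi$,*
$$\max_{I\ \mathrm{admissible}}|A_{\phi_n}(I)-\lambda D_{\phi_n}(I)|=o_P(n).$$

### 6.1 Gluing

A *strand* is a segment that is a crosscut of a vertical strip bounded by lattice lines. Conditioning on a strand pins the hexagons on its left black and those on its right white.

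An end $u$ of a strand is *$(r,\rho)$-clean* if the other end lies outside $B(u,2r)$, and the part of the strand between $u$ and any of its points in $B(u,2r)$ stays in $B(u,\rho)$. All strips below have width at least $2r$.

Two disjoint segments crossing a half-annulus give three alternating arms. By (H), for a lattice line segment of length $l\geq r$,
$$P(\text{two segments in a half-plane go from distance }r\text{ to distance }\rho\text{ of one of its points})\le Clr/\rho^2. \tag{9}$$

**Lemma 9.** *Let $u$ be an $(r,\rho)$-clean terminal point of a strand $I$, and $u'$ an $(r,\rho')$-clean initial point of a strand $I'$. Let $\Gamma$ be an arc from $u$ to $u'$, of length at most $Kr$, that leaves both strips horizontally. Suppose its $2r$-neighbourhood is an embedded tube that meets the strands only in the two end balls.*

*Condition on $I$, on $I'$, and on any spins and marks at distance more than $r$ from $\Gamma$. With probability at least $c_K$, the interface continuing $I$ reaches $I'$ while staying in the union of the tube and the parts of $B(u,\rho)$ and $B(u',\rho')$ in the respective strips.*

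*Proof.* Take a thin lane parallel to $\Gamma$ on its left. At each end, continue it along the circle of radius $r/2$, entering the strip on the black side of the strand and making a half-turn inside the strip. The strand separates the two ends of this half-turn.

Remove the pinned hexagons from the lane and keep the component running along $\Gamma$. Inside the lane, this component is bordered only by black pinned hexagons. By monotonicity and (R), with probability at least $c_K$ it contains a black path joining the left sides of $I$ and $I'$.

Condition on this component and repeat with a white lane on the right. The two paths and the end pieces of the strands form a circuit around $\Gamma$ whose colour changes only at $u$ and $u'$. The interface entering at $u$ must leave at $u'$. ∎

### 6.2 Gates

A *gate* of size $m$ consists of two things:

- a left-to-right strand $g\subset[-3m,3m]^2$ of the strip $|x|\le3m$, with $(\kappa m,m)$-clean ends;
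- the values of all spins and marks in the band $[-m,m]\times[-4m,4m]$.

By (R) and (9), we can fix $\kappa>0$ so that a gate occurs with probability at least $c$. By (2), the number of occurring gates has bounded moments. Let $\nu$ be the law on gates proportional to their probability of occurrence.

A gate *at* $v\in\mathbb Z^2$ is a gate translated by $100mv$. Given two or three positions, define a law $Q$ by sampling independent gates from $\nu$ and conditioning $P$ on their occurrence. By (M), up to a bounded factor and an additive $o(1)$,
$$Q(\mathcal E)\ \text{ equals }\ E\big[\#\{\text{tuples of occurring gates for which }\mathcal E\text{ holds}\}\big]. \tag{10}$$
In particular, tightness and Proposition 7, at scale $m$, carry over to $Q$.

Cut $g$ each time it completes a crossing of $\{|x|\le m/2\}$. The number of pieces is tight. They lie alternately in $\{x\le m/2\}$ and $\{x\ge-m/2\}$. Let $A^-(g)$ and $A^+(g)$ be the sums of $A$ over the two kinds of pieces.

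A *region from $v$ to $v'$* is a fixed compact set $U$ containing $100v+[1,3]\times[-3,3]$ and $100v'+[-3,-1]\times[-3,3]$. Let $E_U$ be the event that a segment $J\subset mU$ leads from the end of the gate $g$ at $v$ to the start of the gate $g'$ at $v'$. On this event put
$$X_U=\big(A^+(g)+A(J)+A^-(g')\big)/m .$$
Given the gates, $E_U$ and $X_U$ depend only on variables near $mU$. By (M), disjoint regions are therefore conditionally independent up to $o(1)$, uniformly in the gates.

Call $v$ *forward* if $v_1\ge1$, and then put
$$U_v=[1,100v_1-1]\times[\min(0,100v_2)-10,\ \max(0,100v_2)+10].$$
Below, $\approx$ means equality up to an error tending to $0$ in $Q$-probability.

**Lemma 10.** *There are functions $Y_m$ of two gates, tight as $m\to\infty$, with the following property. Every sequence $m\to\infty$ has a subsequence and a real-linear map $L$, with $\|L\|\le C$, such that for every forward $v$:*

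*(a) if $U\subset[1,100v_1-1]\times\mathbb R$ is a region from $0$ to $v$, then $X_U\approx L(100v)+Y_m$ on $E_U$;*

*(b) if $U$ is a region from $v$ to $0$ disjoint from $U_v$, then $X_U\approx-L(100v)-Y_m$ on $E_U$.*

*Proof.* Let $U$ and $W$ be disjoint regions joining two gates in opposite directions. On $E_U\cap E_W$ the interface closes into a loop. Since $A$ vanishes on whole loops, Proposition 7 gives $X_U+X_W\approx0$ there.

Suppose $E_W$ has conditional probability at least $c_W>0$ for all gates. Let $\mu_W$ be a coordinatewise median of $X_W$, given $E_W$ and the gates. By conditional independence,
$$\tfrac12c_W\,Q\big(E_U,\ \operatorname{Re}(X_U+\mu_W)>\eta\big)\le Q\big(E_U\cap E_W,\ \operatorname{Re}(X_U+X_W)>\eta\big)+o(1).$$
The same holds for the other sign and for imaginary parts. Hence
$$X_U\approx-\mu_W\quad\text{on }E_U. \tag{11}$$

By Lemma 9, the hypothesis on $W$ holds for $U_v$. It also holds for a return region from $v$ to $0$ passing above any given regions of type (a). Put $f_v=\mu_{U_v}$. Taking $W=U_v$ in (11) gives $X_U\approx-f_v$ in case (b). Taking a common return region for $U$ and $U_v$ gives $X_U\approx f_v$ in case (a).

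Next place gates $1,2,3$ at $0,v,v+w$. Choose a return region $W$ that avoids the middle gate and the regions $U_v$, $100v+U_w$ and $U_{v+w}$. By (M), the middle gate has negligible influence on $W$. So the proof of (11) applies to the two consecutive forward connections. They occur together with conditional probability bounded below. We obtain, for independent gates,
$$f_v(1,2)+f_w(2,3)\approx f_{v+w}(1,3). \tag{12}$$
Each $f_v$ is tight, by Proposition 6 and Lemma 9.

Let $e=(1,0)$. With a fourth independent gate, (12) gives
$$(f_v-f_e)(1,2)\approx(f_{v+e}-f_{2e})(1,3)\approx(f_v-f_e)(4,3).$$
The two outer terms are independent. Hence $f_v-f_e\approx k_m(v)$ for deterministic bounded constants $k_m(v)$.

Substituting in (12) gives $k_m(v+w)=k_m(v)+k_m(w)+k_m(2e)+o(1)$. Along a subsequence, $k_m(v)+k_m(2e)$ therefore converges to an additive function of the forward vector $v$. It has the form $L(100v)$ with $L$ real-linear. Tightness of $f_e$, $f_{2e}$ and $f_{(1,1)}$ bounds $\|L\|$ independently of the subsequence. Take $Y_m=f_e-k_m(2e)$. ∎

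### 6.3 Proof of Proposition 8

Apply Lemma 10 with $m=\lfloor\varepsilon n\rfloor$ for $\varepsilon=1,\frac12,\frac13,\dots$. Along a diagonal subsequence of $n$ we obtain maps $L^\varepsilon$. From now on let $\varepsilon\to0$ along a sequence for which $L^\varepsilon\to L$.

**Step 1: strands.** Fix $\eta>0$ and a vertical strip of width proportional to $n$. We show that all its strands $I\subset\Lambda_n$ of diameter at least $\eta n$ satisfy
$$A(I)=L(\Delta I)+o_P(n). \tag{13}$$
By the symmetry $z\mapsto-z$, it suffices to treat strands starting on the left line.

Put $r=\kappa m$ and $\rho=\varepsilon^{1/3}n$. By (9), outside probability $C\varepsilon^{1/3}$, all these strands have $(r,\rho)$-clean ends $u,u'$ at distance at least $1000m$. We consider only strands with this property.

Let $I^\circ$ be the part of $I$ between its last visit to $B(u,2r)$ and its first visit to $B(u',2r)$. Call $I$ *bad* if $|A(I^\circ)-L^\varepsilon(\Delta I^\circ)|>\eta n$.

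Assign two gate positions to $I$, as follows.

- The entrance gate is between $200m$ and $300m$ to the left of $u$, and within height $50m$ of $u$.
- If $u'$ is on the right line, place the exit gate symmetrically to the right of $u'$.
- If $u'$ is on the left line, place the exit gate one grid column to the left of the entrance gate. Its height is between $100m$ and $200m$ from that of $u'$, on the side of $u$.

Join the entrance gate to $u$, and $u'$ to the exit gate, by arcs of length $O(m)$ as in Lemma 9. In the last case, the second arc runs left from $u'$ past both columns and then turns into the exit gate. It avoids the forward rectangle leading from the exit gate to the entrance gate.

Consider triples consisting of a strand and two gates occurring at its assigned positions. The gates are at distance at least $100m$ from the strip. By (M) and (2), the number of triples has second moment bounded independently of $\varepsilon$, for large $n$.

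Call a triple *glued* if both connections of Lemma 9 occur. Given $I$, badness depends only on variables at distance more than $r$ from the arcs. So Lemma 9 and (M) give
$$E\,\#\{\text{bad strands}\}\le C\,E\,\#\{\text{glued triples with a bad strand}\}+o(1), \tag{14}$$
with $C$ independent of $\varepsilon$.

In a glued triple, the segment between the gates is $J_1I^\circ J_2$, where $\operatorname{diam}J_i\le3\rho$. It lies in a region of type (a) if $I$ crosses the strip, and of type (b) otherwise. For fixed $\varepsilon$, finitely many positions and regions suffice. By (10), Lemma 10 and Proposition 7, simultaneously for all glued triples,
$$|A(I^\circ)-L^\varepsilon(\Delta I^\circ)|\le\big(m|Y_m|+|A^+(g)|+|A^-(g')|\big)+|A(J_1)|+|A(J_2)|+C\rho+o_P(n).$$

The bracket divided by $m$ is tight. It depends only on variables near the gates, which are asymptotically independent of the strip. So the expected number of triples for which the bracket exceeds $\sqrt\varepsilon\,n$ tends to $0$ as $n\to\infty$ and then $\varepsilon\to0$. The terms $A(J_i)$ are controlled by (7).

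In this double limit, the probability that some glued triple is bad tends to $0$. By the second-moment bound, so does the right side of (14). Finally, (7) and Proposition 7 let us replace $I^\circ$ by $I$. Since $\eta$ is arbitrary, (13) follows.

**Step 2: all segments.** Draw vertical lattice lines with spacing about $wn$. By (R), a segment in $\Lambda_n$ that stays between two consecutive lines and has diameter more than $\sqrt w\,n$ exists with probability at most $Cw^{-2}e^{-c/\sqrt w}$. By (7) and Proposition 7, it therefore suffices to treat admissible segments with both ends on these lines, for fixed $w$.

Let $r=\theta n$, with $\theta\ll w$. Decompose such a segment into rounds. A round starts on a line and ends at the first visit to a line after reaching distance $r$, or at the end of the segment.

A round starting in the $r$-box $b$ consists of a segment in $5b$, possibly followed by one strand of diameter more than $r$. At most $N(b)$ rounds start in $b$. Proposition 7 and (13) give
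$$|A(I)-L(\Delta I)|\le C\sum_bN(b)(M(b)+r)+o_P(n),$$
where the sum is over boxes meeting both a line and an admissible segment. By (8), its expectation is at most $Cw^{-1}\theta^cn$. Thus (13) holds uniformly over admissible segments.

**Step 3: symmetry.** The model is invariant under rotation by $\omega$, and $A$ is covariant. So Step 2 also holds with $\omega^{-1}L\omega$ in place of $L$. By (R), with probability bounded below there is a loop surrounding the origin at distance of order $n$. Its segments have macroscopic displacements in every direction. Hence $\omega^{-1}L\omega=L$, which means that $L(z)=\lambda z$ for some $\lambda\in\mathbb C$.

**Step 4: weights.** Cut $\pi(I)$ into rim paths of diameter between $r/2$ and $r=\theta n$, and one last smaller path. At most $N(b)$ of them start in $b$. On each of these, replace $\phi_n$ by its value at the centre of $b$. This changes $\phi_n$ by $O(\theta)$.

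By (8), applied to $A$ and $A'$, the total error is bounded uniformly in $I$ by a variable of expectation at most $C\theta^{-2}\cdot\theta r\cdot\theta^c=C\theta^cn$. Step 2 applies to each of the tight number of pieces. Let $\theta\to0$. ∎

## 7. Cardy's formula in the bulk

Let $(\Omega;a,b,c,d)$ have smooth boundary. Let $\widehat\Omega_n$ be the union of the cells meeting $n\overline\Omega$, with holes filled. These cells have diameter at most $\log^2n$ and are attached to $n\overline\Omega$, so $\widehat\Omega_n$ approximates $\Omega$. Mark the boundary mid-edges closest to $na,nb,nc,nd$.

**Proposition 11.** *Under $P$, the probability of a black crossing of $\widehat\Omega_n$ from $ab$ to $cd$ tends to $\Pi(\Omega)$.*

*Proof.* Work along a subsequence given by Proposition 8. Write $u_0,u_1,u_2$ for $a,b,c$. Join the corresponding marks to $\infty$ by three exterior edges $f_0,f_1,f_2$. This gives a map with three exterior cells.

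Colour the two exterior cells beside $f_j$ black and the third white. Let $\gamma_j$ be the rim containing the step $(\infty,f_j)$. The edges $f_j$ are in clockwise order around $\infty$. So, by Lemma 4, the probability given the cells that $(x,e_i)\in\gamma_j$ depends only on $i-j$. For $\phi\in C_c^\infty(\Omega)$ this yields
$$EA_{\phi_n}(\gamma_j)=\omega^jEA_{\phi_n}(\gamma_0),\qquad EA'_{\phi_n}(\gamma_j)=\omega^{-j}EA'_{\phi_n}(\gamma_0). \tag{15}$$

*The observables.* Draw $\gamma_j$ as a simple closed curve through its cells, crossing the edge of each step near its junction. Let $h_j^n(z)$ be the probability that $nz$ is on its left.

Every step of $\gamma_j$ is joined by black paths to the two arcs adjacent to $u_j$, and by a white path to the opposite arc. One of these paths has diameter at least $cn$. By (1), $\gamma_j$ has a step within distance $s\ge1$ of a given point with probability at most $C(s/n)^c$.

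Along a further subsequence, $h_j^n$ therefore converges uniformly to a continuous function $h_j$ on $\overline\Omega$, with
$$h_j(u_j)=1,\qquad h_j=0\text{ on the arc opposite }u_j. \tag{16}$$

The same estimate shows that $\gamma_j$ has $O(n^{2-c})$ steps in expectation. The sum $D_{\phi_n}(\gamma_j)$ differs from $\int_{\gamma_j}\phi_n\,dz$ by $O(n^{-1}\log^Cn)$ per step, as one sees by rerouting the curve through the barycentres. By Green's formula,
$$n^{-1}ED_{\phi_n}(\gamma_j)\to m_j:=2i\int_\Omega h_j\,\bar\partial\phi .$$

*Applying rigidity.* Fix a compact neighbourhood $K\subset\Omega$ of the support of $\phi$. The interface through $\infty$ has a tight number of maximal segments in $nK$ that meet the support of $\phi_n$. Each is an admissible segment of the full-plane configuration. The steps of $\gamma_j$ on it form the rim path of a subsegment.

Proposition 8 thus gives $A_{\phi_n}(\gamma_j)-\lambda D_{\phi_n}(\gamma_j)=o_P(n)$. By (3) this variable is $O(n)$ in $L^2$, so its expectation is $o(n)$. Now (15) becomes
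$$\lambda\,(m_j-\omega^jm_0)=0,\qquad(1-\lambda)(m_j-\omega^{-j}m_0)=0 .$$

*Identification.* At least one of $\lambda$ and $1-\lambda$ is nonzero. So, for one sign $\sigma$, we have $\bar\partial h_j=\omega^{\sigma j}\bar\partial h_0$ as distributions. It follows that $\sum_jh_j$ and $H=\sum_j\omega^{\sigma j}h_j$ are holomorphic. The first function is real, so it equals $1$ by (16).

Hence $H$ sends $u_j$ to $\omega^{\sigma j}$, and sends each boundary arc into the corresponding side of the triangle with vertices $1,\omega,\omega^2$. By the argument principle, $\sigma=+1$ and $H$ is the conformal map onto this triangle. Therefore
$$h_0(d)=\frac{|H(d)-H(c)|}{|H(a)-H(c)|}=\Pi(\Omega),$$
by the Schwarz–Christoffel formula.

If $\gamma_0$ meets the arc $ca$ in $cd$, it provides a black crossing. If it meets it in $da$, the white path from that step to $bc$ rules out a black crossing. So the crossing probability tends to $h_0(d)$. This limit does not depend on the subsequence. ∎

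## 8. Proof of Theorem 1

A black crossing fails exactly when a white path joins the other two arcs, and $F(u)+F(1-u)=1$. So it suffices to prove that the lower limit is at least $\Pi(\Omega)$ for all boundary conditions.

Extend the conformal map from a rectangle onto $\Omega$ to a homeomorphism of the plane. Take the image of a slightly longer and thinner rectangle, and approximate it by a smooth quadrilateral $\Omega'$. Its end arcs lie outside $\overline\Omega$. By Radó's theorem we can arrange $\Pi(\Omega')>\Pi(\Omega)-\eta$. Let $T\supset\overline{\Omega'}$ be the image of an open rectangle whose closure still avoids $bc$ and $da$.

Put $\ell=\log^2n$. The *bulk* consists of the sites of $\Omega_n\cap nT$ at distance more than $\ell$ from $\partial\Omega_n$. A *contact* of a black cluster of the bulk is one of its sites adjacent to a site within $\ell$ of $\partial\Omega_n$.

*A crossing cluster.* We first work under $P$. By Proposition 11, with probability at least $\Pi(\Omega)-\eta-o(1)$ there is a black crossing of $\widehat\Omega'_n$. Shortcut it so that it visits each bulk cluster during a single interval.

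The path then enters some bulk cluster $K$ near $a_nb_n$ and leaves it near $c_nd_n$. From each of these two contacts, a black path avoiding $K$ travels distance $\rho n$. Here $\rho>0$ is fixed and small enough that the $2\rho n$-ball around either contact lies in $nT$ and avoids the other three arcs.

*It has many contacts.* We claim that, for a small $\kappa>0$, outside probability $o(1)$, both contacts have at least $n^\kappa$ contacts of $K$ within distance $\rho n$.

Distinct crossing clusters are separated by macroscopic interfaces, so their expected number is bounded by (2). We may therefore condition on a given $K$ being a bulk cluster. Its bulk neighbours are white. By monotonicity, the spins off $K$ are dominated by $P$ with only those sites of $K$ pinned black that border the complement of the bulk.

Call a contact *sparse* if fewer than $n^\kappa$ contacts lie within $\rho n$ of it. There are $O(n^\kappa)$ sparse contacts. Consider an escaping path as above from one of them. It contains a piece of diameter at least $\sqrt n$ that starts on the $\ell$-ball of one of the nearby contacts and avoids all these balls. By (M) and (1), the total probability is at most $Cn^{2\kappa}(\ell/\sqrt n)^c+o(1)$. This proves the claim for small $\kappa$.

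*Reaching the boundary.* The existence of a bulk cluster with these many contacts is a bulk event. By (M), it has probability at least $\Pi(\Omega)-\eta-o(1)$ under every boundary condition.

Condition on the bulk. Near each of the two arcs, choose $cn^\kappa/\ell^2$ of these contacts at mutual distances at least $10\ell$. For such a contact $v$, let $y$ be a nearest boundary point. The lens $B(v,|v-y|)\cap B(y,\ell)$ lies in $\Omega_n$ and misses the bulk.

Apply (R) at $O(\log\ell)$ dyadic scales along $[v,y]$, together with FKG, and force a bounded number of spins at both ends. This joins $v$ to the boundary with probability at least $\ell^{-C}$, whatever happens at the other contacts. With probability tending to one, an attempt succeeds at each arc. Let $\eta\to0$. ∎

## 9. Proof of Theorem 2

We need Cardy's formula in slit domains, whose boundaries need not converge to Jordan curves.

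**Lemma 12.** *Let $\Omega_n$ be simply connected domains bounded by edges of the hexagonal lattice. Let $\psi_n:(0,l_n)\times(0,1)\to\Omega_n$ be conformal. Suppose $l_n\to l\in(0,\infty)$ and $\psi_n/n$ converges locally uniformly to a conformal map.*

*Pin all hexagons along the boundary. Suppose those along the images of the vertical sides are black, except within $o(1)$ of the corners in rectangle coordinates. Then these two black sets are joined by a black path with probability at least $\Pi((0,l)\times(0,1))-o(1)$.*

*Proof.* By Beurling's estimate, hexagons have uniformly vanishing diameter in rectangle coordinates. Fix $\varepsilon'\ll\varepsilon$ and apply Theorem 1 to a discretization of the image of $[\varepsilon',l-\varepsilon']\times[\varepsilon,1-\varepsilon]$.

If it has a black crossing, reveal the lowest one, $\zeta$, and the spins below it in this quadrilateral. It suffices to show that $\zeta$ is joined to the left side with conditional probability close to one when $\varepsilon'/\varepsilon$ is small. The right side is treated in the same way.

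Let $y$ be the height of the left end of $\zeta$. Extend $\zeta$ horizontally, in rectangle coordinates, to a crosscut, and let $U$ be the part of the domain above it. If the connection fails, then by duality a white path in $U$ joins the two circular ends of the half-annulus
$$V=\psi_n\{2\varepsilon'<|z-iy|<\varepsilon/2\}.$$
All pinned or revealed hexagons along $U\cap V$ are black.

The crosscuts of $V$ separating its circular ends form a curve family of modulus $\mu=\pi^{-1}\log(\varepsilon/4\varepsilon')$. Let $t$ be the infimum of their diameters; it is at least of order $n$. A path of diameter $s$ joining the circular ends meets all these crosscuts. So the metric $1/t$ on a disc of radius $s+t$ is admissible for the family, and $\mu\le\pi(s/t+1)^2$. Thus
$$s\ge3t',\qquad t':=t\big(\sqrt{\mu/\pi}-1\big)/3 .$$

Choose a crosscut $\chi$ of diameter at most $2t$, and a point $z\in\chi$. The component of $V\cap B(z,t')$ containing $\chi$ misses one circular end. Let $V'$ be its part on that side of $\chi$.

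Every crossing of $V$ contains a path in $V'$ from $\chi$ to $\partial B(z,t')$. Between radii $3t$ and $t'/2$, the set $V'\cap U$ is bordered only by black hexagons. By monotonicity and (1), the white path has conditional probability at most $C(t/t')^c$. This tends to $0$ with $\varepsilon'/\varepsilon$. ∎

*Tightness.* We use the theorem of Kemppainen and Smirnov [KS, Theorem 1.5 and Corollaries 1.7–1.8]. A crossing of an annulus whose inner circle meets the boundary is *unforced* if it occurs in a component of the annulus, within the current slit domain, that does not separate the tip from the target.

Their hypothesis is that, at every stopping time, unforced crossings of annuli of a fixed large ratio have conditional probability less than $1/2$. Their conclusion is that the curves are tight, that subsequential limits are Loewner curves, and that the driving functions converge along with the curves.

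In our model, a non-separating component is bordered by only one colour within the annulus. An interface crossing it provides a crossing of the opposite colour. Apply monotonicity and (1) to the union of the black-bordered components, and likewise to the white-bordered ones. This bounds the probability by $C(\max(r,1)/R)^c$. Annuli of bounded outer radius and sufficiently large ratio have no unforced crossing. The hypothesis therefore holds.

*The driving function.* Map $\Omega_n$ onto the upper half-plane with $a_n\mapsto0$ and $b_n\mapsto\infty$, choosing convergent normalizations. We may assume that the negative axis is black. Let $W$ be the driving function and $g_t$ the Loewner maps. Stop when $t$ or $|W_t|$ reaches a fixed level. The hull then stays in a fixed half-disc.

Take $x$ large, and recolour black the boundary hexagons along $[x,2x]$. They lie at distance at least $cn$ from the stopped curve. By (M), this changes the law of the stopped curve by $o(1)$ in total variation.

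Under the new measure, the conditional probability that the two black boundary arcs are joined is a bounded martingale of the exploration. Any sequence of possible stopped slit domains has a subsequence satisfying the hypotheses of Lemma 12, by normality of the maps $g_t^{-1}$. Applying the lemma to both colours shows that the martingale equals $1-F(u_t)+o(1)$ uniformly, where
$$u_t=\frac{g_t(x)-W_t}{g_t(2x)-W_t}.$$

Hence, for every subsequential limit and all but countably many stopping levels, the stopped process $F(u_t)$ is a martingale for all large $x$. From $g_t(x)=x+2t/x+O(x^{-2})$ we get
$$u_t=\frac12-\frac{W_t}{4x}+\frac{6t-W_t^2}{8x^2}+O(x^{-3}),$$
uniformly up to the stopping time. Since $F'(1/2)>0$ and $F''(1/2)=0$, letting $x\to\infty$ shows that $W_t$ and $W_t^2-6t$ are continuous local martingales. By Lévy's characterization, $W/\sqrt6$ is a standard Brownian motion. Every subsequential limit is therefore SLE₆. ∎
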